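\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[margin=2.5cm]{geometry}

\def\Z{\mathbb Z}
\def\P{\mathbb P}
\def\E{\mathbb E}
\def\G{\mathbb G}
\def\V{\mathcal V}
\def\B{\mathrm B}
\def\Q{\mathrm Q}
\def\Sk{\mathsf S}
\def\prw{\mathrm P}
\def\lr{\leftrightarrow}
\def\nlr{\nleftrightarrow}
\def\eps{\varepsilon}
\def\dext{\partial_{\mathrm{ext}}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\capa}{cap}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Sharp phase transition for the vacant set of random walk loop soup}
\author{Claude}
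\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study percolation of the set of vertices of $\Z^d$ not visited by the random walk loop soup of intensity $\alpha$. We prove that for $d\ge5$ its phase transition is sharp. Above the critical intensity $\alpha_*$ connection probabilities decay exponentially, and at every $\alpha<\alpha_*$ local uniqueness holds, without sprinkling. The latter was conjectured by Alves and Sapozhnikov and was known only for small $\alpha$. For $d=3,4$ we obtain the same conclusions under the assumption $\alpha_*>1$, which we do not verify.

The main ingredient holds for all $d\ge3$ and $\alpha\ge1$. Although large loops are scale invariant, the loops of diameter greater than $L$ can be traded for a polynomially small increase of the intensity, with an error stretched exponentially small in $L$. This rests on a H\"older-type inequality for the loop soup with an added random walk, which we derive from the double dimer structure of the soup at intensity one.
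\end{abstract}

\section{Introduction}

Fix $d\ge3$. A \emph{based loop} of length $n\ge2$ is a sequence $(x_1,\dots,x_n)$ of vertices of $\Z^d$ in which cyclically consecutive terms are neighbors, and a \emph{loop} is a based loop up to cyclic shifts. Give each based loop of length $n$ the weight $\frac1n(2d)^{-n}$, and let $\mu(\ell)$ be the total weight of the representatives of the loop $\ell$. The \emph{random walk loop soup} $\mathscr L^\alpha$ is the Poisson point process with intensity $\alpha\mu$. Its \emph{vacant set} $\V^\alpha$ consists of the vertices visited by none of its loops. We write $\alpha_*$ for the supremum of those $\alpha$ for which $\V^\alpha$ has an infinite cluster.

The loop soup was introduced in \cite{LT} and is closely tied to the Gaussian free field \cite{LeJ,Lupu}. Percolation of the loops themselves has been studied in \cite{CS,Ch} and, more recently, in \cite{BDKM,Gao}. The vacant set was investigated by Alves and Sapozhnikov \cite{AS}. With $\B_n=[-n,n]^d\cap\Z^d$, they showed that for small $\alpha$ there are $c,C\in(0,\infty)$ such that for all $n\ge1$,
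\begin{gather}
\P\left[\B_n\text{ meets an infinite cluster of }\V^\alpha\right]\ge1-Ce^{-n^c},\label{lu1}\\
\P\left[\begin{array}{c}\text{all connected subsets of }\V^\alpha\cap\B_n\text{ of diameter}\ge n/10\\ \text{lie in the same cluster of }\V^\alpha\cap\B_{2n}\end{array}\right]\ge1-Ce^{-n^c}.\label{lu2}
\end{gather}
They also proved that these two estimates give a detailed description of the infinite cluster, and conjectured that they hold for every $\alpha<\alpha_*$.

For Bernoulli percolation the corresponding statement follows from the theorem of Grimmett and Marstrand \cite{GM}, of which a new proof was recently found by Diskin, Easo, Radhakrishnan, Sudakov and Tassion \cite{DERST}. Sharpness has also been established for the two best known strongly correlated models: level sets of the Gaussian free field \cite{DGRS}, and the vacant set of random interlacements \cite{DGRST,GRS}. Both proofs compare the model with finite range ones, and the comparison improves with the scale. For instance, a box of size $R$ is crossed by about $R^{d-2}$ interlacement trajectories, and these can be cut and recombined into shorter ones. For the loop soup no such improvement is apparent. A box of size $R$ meets a number of loops of size $R$ that is of order one, whatever $R$ is, and a single one of them might decide whether the box is crossed. To our knowledge, neither half of sharpness was known for $\V^\alpha$ in any dimension.

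\medskip

Let $\V^\alpha_L\supseteq\V^\alpha$ be the vacant set of the loops of $\mathscr L^\alpha$ of diameter at most $L$, let $\alpha_*(L)$ be its critical intensity, and put $\alpha_\infty=\lim_{L\to\infty}\alpha_*(L)\ge\alpha_*$. Our main result is the following.

\begin{theorem}[Sharpness]\label{thm:main}
Let $d\ge5$, or let $d\in\{3,4\}$ and assume that $\alpha_*>1$. Then $\alpha_\infty=\alpha_*$, and for each $\alpha\ne\alpha_*$ there are $c,C\in(0,\infty)$ such that for all $n\ge1$,
\begin{enumerate}
\item[(a)] if $\alpha<\alpha_*$, then \eqref{lu1} and \eqref{lu2} hold;
\item[(b)] if $\alpha>\alpha_*$, then $\P[0\text{ is connected to }\Z^d\setminus\B_n\text{ in }\V^\alpha]\le Ce^{-cn}$.
\end{enumerate}
\end{theorem}

Part (a) is exactly the hypothesis of \cite[Theorem~1.4]{AS}, with $\alpha_1=\alpha_*$.

\begin{corollary}
In the setting of Theorem~\ref{thm:main}, the results of \cite{DRS,PRS,S} listed in \cite[Theorem~1.4]{AS} hold for the infinite cluster of $\V^\alpha$ at every $\alpha\in(0,\alpha_*)$. They include bounds on chemical distances, the shape theorem, and, for the random walk on the cluster, the quenched invariance principle, Gaussian heat kernel bounds and the local central limit theorem.
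\end{corollary}

The restriction $d\ge5$ is used only to check that $\alpha_*>1$. Everything else is contained in the next two theorems, which hold in all dimensions.

\begin{theorem}[Local uniqueness]\label{thm:lu}
Let $d\ge3$. If $\alpha_\infty>1$, then \eqref{lu1} and \eqref{lu2} hold for every $\alpha<\alpha_\infty$, with constants depending on $d$ and $\alpha$.
\end{theorem}

\begin{theorem}[Removal of large loops]\label{thm:approx}
Let $d\ge3$ and $b\ge1$. There are $c,C\in(0,\infty)$ such that for all $\alpha\in[1,b]$, $L,n\ge1$ and every increasing event $A$ determined by the configuration in $\B_n$,
\[
\P\big[\V_L^{\alpha+CL^{-1/8}}\in A\big]-Cn^de^{-L^c}\ \le\ \P[\V^\alpha\in A]\ \le\ \P[\V^\alpha_L\in A].
\]
\end{theorem}

Theorem~\ref{thm:approx} gives decoupling inequalities whose error decays with the size of the boxes. In particular, condition {\bf P3} of \cite{DRS} holds on bounded intervals of intensities greater than $1$. This contrasts with \cite[Remark~6.2]{AS}, where it is argued that {\bf P3} fails for $d\ge5$ and small $\alpha$.

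The value $1$ comes from the following observation. Since $\Z^d$ is bipartite, the law of the occupation field of $\mathscr L^1$ is given by squares of dimer partition functions, and an added path corresponds to a pair of monomers. The Cauchy--Schwarz inequality then bounds the effect of $k$ added paths by the geometric mean of the effects of $0$ and $2k$ paths. Iterating this, we find that the soup absorbs an extra random walk at a very small cost (Proposition~\ref{prop:holder}). Paths as pairs of monomers are familiar from the double dimer model, see e.g.\ \cite{QT}. At intensity $\frac12$, added paths are related to the continuous occupation field by isomorphism theorems and by the switching identity of \cite{W}, but that field does not determine the vacant set.

To pass from Theorem~\ref{thm:approx} to Theorem~\ref{thm:lu} we follow the interpolation strategy of \cite{DGRS}, and we treat the truncated soup by the method of \cite{DERST}. The multiscale bridging constructions of \cite{DGRS,DGRST} are replaced by a short argument based on the FKG and Poincar\'e inequalities (Lemma~\ref{l:resample}).

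\begin{remark}
We do not prove that $\alpha_*>1$ for $d=3,4$, so Theorem~\ref{thm:main}(a) is conditional there. The assumption should hold with a wide margin: $\V^1$ has density about $0.66$ for $d=3$ and $0.81$ for $d=4$, while the numerical thresholds of Bernoulli site percolation are about $0.31$ and $0.20$. The bound in (b) holds unconditionally for all $d\ge3$ and $\alpha>\max\{\alpha_*,1\}$. We say nothing about $\alpha=\alpha_*$.
\end{remark}

\emph{Overview of the paper.} Section~\ref{sec:prelim} contains notation and general tools. In Section~\ref{sec:holder} we prove the inequality for an added random walk, and in Section~\ref{sec:approx} we deduce Theorem~\ref{thm:approx}. Section~\ref{sec:trunc} proves sharpness for $\V^\alpha_L$. In Section~\ref{sec:seed} we transfer it to a finite size estimate for the full soup, from which Theorem~\ref{thm:lu} is derived in Section~\ref{sec:lu}. Section~\ref{sec:main} completes the proof of Theorem~\ref{thm:main}.

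\section{Notation and preliminaries}\label{sec:prelim}

Distances and diameters refer to the $\ell_\infty$-norm $\|\cdot\|$. We write $\B(x,r)$ and $\B(A,r)$ for the closed $r$-neighborhoods in $\Z^d$ of a vertex and of a set, and $\partial A$, $\dext A$ for the inner and outer vertex boundaries. Loops and paths are identified with their ranges when used as sets, and $|\ell|$ denotes length. By ``$A\lr B$ in $D$'' we mean that a vacant nearest neighbor path in $D$ joins $A$ to $B$. Events and functions are called increasing if they increase with the \emph{vacant} set. Constants $c,C$ may change from line to line and depend on $d$ and on the parameters fixed in the statement being proved. Numbered constants keep their values.

A \emph{domino} is a loop of length $2$; it has measure $(2d)^{-2}$. Marking $x$ whenever the domino $\{x,x+e_1\}$ is present, we see that
\begin{equation}\label{noise}
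\V_L^{\alpha+\delta}\text{ is stochastically dominated by }\V_L^\alpha\setminus\mathcal N,
\end{equation}
where $\mathcal N$ is an independent Bernoulli set of density $1-e^{-\delta/4d^2}$. In particular, $\alpha_\infty<\infty$.

Let $\prw_x$ be the law of the simple random walk $X$ from $x$, $g$ its Green function, and $H_A$ the entrance time in $A$. We use the following standard facts \cite{La}: $g(x,y)\asymp(1+\|x-y\|)^{2-d}$; $\prw_x[H_A<\infty]=\sum_yg(x,y)e_A(y)$, where the equilibrium measure $e_A$ has mass $\capa(A)$; $\prw_0[X_n=0]\le Cn^{-3/2}$; $\prw_0[\max_{k\le n}\|X_k\|\ge r]\le Ce^{-cr^2/n}$; the Harnack inequality; and (see \cite[Lemma~2.1]{AS})
\begin{equation}\label{harm}
\sum_{x\in\partial\B_m}\ \sup_{y\notin\B_{3m}}\prw_y\big[H_{\partial\B_m}<\infty,\ X_{H_{\partial\B_m}}=x\big]\le C.
\end{equation}

Let $A,B$ be disjoint finite sets. A loop that visits both is a concatenation of excursions from $A$ to $B$ and from $B$ to $A$. By \cite[Proposition~3.4]{AS}, given their endpoints, all these excursions in the soup are independent random walk bridges. Moreover, the loops with exactly $j$ excursions from $A$ to $B$ have measure $\frac1j\sum_{x\in A}\prw_x[\text{the $j$th return from $B$ to $A$ is at }x]$. This is at most $\kappa q^{j-1}$, where
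\[
q=\sup_{y\in B}\prw_y[H_A<\infty],\qquad\kappa=\sum_{x\in A}\sup_{y\in B}\prw_y[H_A<\infty,\ X_{H_A}=x].
\]
Hence, if $q\le\frac1{2e}$, the number $\mathcal Z$ of excursions from $A$ to $B$ in $\mathscr L^\beta$ satisfies
\begin{equation}\label{exc}
\E\big[e^{\mathcal Z}\big]\le\exp(2e\beta\kappa),\qquad\text{and}\qquad\mu[\ell\text{ visits }A\text{ and }B]\le2\kappa.
\end{equation}
(This replaces \cite[Lemma~3.6]{AS}, whose statement omits the factor $\kappa$.) Covering $\B_{2m}$ by boxes of radius $cm$ and using \eqref{harm}, we get
\begin{equation}\label{bigloops}
\mu[\ell\cap\B_{2m}\ne\emptyset,\ \diam\ell>m]\le C,\qquad m\ge1.
\end{equation}

Now let $\V$ be the vacant set of a Poisson process of loops with intensity $\nu\le C\mu$. For a local function $f$ and $S\subset\Z^d$ put
\[
I_S(f)=\E\,|f(\V)-f(\V\setminus S)|.
\]
We use three facts about Poisson processes \cite[Chapters~18--20]{LP}: the FKG inequality; Russo's formula $\frac{d}{dt}\E_{\nu_t}f=-\sum_\ell\dot\nu_t(\ell)I_\ell(f)$ for increasing $f$; and the Poincar\'e inequality, which for an indicator $f$ reads $\mathrm{Var}(f)\le\sum_\ell\nu(\ell)I_\ell(f)$.

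\begin{lemma}\label{l:resample}
Let $A\subseteq A'$ and $H$ be local events, either all increasing or all decreasing. Assume that $H$ is determined by $\V\cap\Lambda$, with $\Lambda$ finite, and that $A'\cap H\subseteq A$. Then
\[
\P[H]\,\P[A'\setminus A]\le\sum_{\ell:\,\ell\cap\Lambda\ne\emptyset}\nu(\ell)\,I_\ell(1_A).
\]
\end{lemma}
\begin{proof}
Let $\bar\P$ be the conditional law given the loops that avoid $\Lambda$. Then $\bar\P[H]=\P[H]$, and two applications of FKG give
\[
\P[H]\,\bar\P[A'\cap A^c]\le\bar\P[H]\,\bar\P[A']\,\bar\P[A^c]\le\bar\P[A]\,\bar\P[A^c].
\]
Apply the Poincar\'e inequality to the loops that meet $\Lambda$ and take expectations.
\end{proof}

The next lemma is proved by a standard reflection argument, as in \cite{Cerf}.

\begin{lemma}\label{l:twopoint}
There is $C_0=C_0(d)$ such that for $\alpha<\alpha_\infty$, $r\ge2$ and $\|x-y\|\le3r$,
\[
\P[x\lr y\text{ in }\V^\alpha\cap\B(x,C_0r)]\ge r^{-C_0}.
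\]
\end{lemma}
\begin{proof}
For each $m\ge1$, the set $\V^\alpha_m$ percolates and has range of dependence $m$. By a Peierls argument, it joins $\B_m$ to $\partial\B_{2m}$ with probability at least $c(d)$. By \eqref{bigloops}, so does $\V^\alpha$. A union bound and symmetry give $z\in\partial\B_m$ with $z_1=m$ and $\P[0\lr z\text{ in }\B_m]\ge cm^{-2d}$. Reflecting in the hyperplane $\{z_1=m\}$ and using FKG, we get $\P[0\lr2me_1\text{ in }\B_{3m}]\ge cm^{-4d}$. It remains to concatenate, by FKG, at most $d$ such connections and $d$ single edges.
\end{proof}

\section{Adding a random walk to the loop soup}\label{sec:holder}

We work with a smooth truncation. Fix a non-increasing $C^1$ function $\chi$ equal to $1$ on $[0,2]$ and to $0$ on $[3,\infty)$. For real $s\ge1$, let $\P_{\beta,s}$ be the law of the Poisson process with intensity $\beta a_s\mu$, where
\[
a_s(\ell)=\lambda^{|\ell|}\,\chi(\diam\ell/s),\qquad\lambda=e^{-1/s},
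\]
and let $\V$ be its vacant set. In the natural coupling,
\begin{equation}\label{sandwich}
\V\supseteq\V^\beta_{3s}\supseteq\V^\beta.
\end{equation}
A nearest neighbor path $\gamma=(x_0,\dots,x_n)$, $n\ge0$, has length $|\gamma|=n$ and weight $w(\gamma)=(\lambda/2d)^n$.

\begin{proposition}\label{prop:holder}
Let $\beta\ge1$, $s\ge1$ and $\Lambda=\B(y,s)$. Let $\rho:\Lambda\to(0,\infty)$ satisfy $\rho(x)\le2de\,\rho(x')$ for neighbors $x,x'$. For a path $\gamma=(x_0,\dots,x_n)$ in $\Lambda$ put $W(\gamma)=\rho(x_0)\rho(x_n)w(\gamma)$, and assume that $\sum_\gamma W(\gamma)\le1$. Let $F\ge0$ be bounded and measurable, and put $F^*(V)=\max_{S\subseteq\Lambda}F(V\setminus S)$. Then for every $p\in\{1,2,4,8,\dots\}$,
\[
\sum_{|\gamma|\ge1}W(\gamma)\,\E_{\beta,s}F(\V\setminus\gamma)\le p^{C}\,\big(\E_{\beta,s}F(\V)\big)^{1-1/p}\,\big(\E_{\beta,s}F^*(\V)\big)^{1/p},
\]
where $C$ depends only on $d$.
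\end{proposition}

\begin{proof}
A union of loops and of paths of positive length has no isolated vertex. We may therefore assume that $F(V)=0$ whenever $\Z^d\setminus V$ has an isolated vertex: imposing this changes neither the left side nor $\E F$, and can only decrease $F^*$. Put
\[
m_k=\sum_{\gamma_1,\dots,\gamma_k}W(\gamma_1)\cdots W(\gamma_k)\,\E F\big(\V\setminus(\gamma_1\cup\dots\cup\gamma_k)\big),
\]
paths of length zero included. Let $m_k'$ be the same sum restricted to paths that start at an odd vertex and end at an even one. Then $m_0=m_0'=\E F$ and $m_k\le\E F^*$.

\smallskip
\emph{Step 1: $m_k'\le\sqrt{m_0\,m_{2k}}$.} Let $Q$ be the matrix on $\Lambda$ with entries $\lambda/2d$ between neighbors and $0$ elsewhere. Since $\beta\ge1$ and $\diam\Lambda\le2s$, the soup is the sum of a Poisson process $\mathscr L_0$ with intensity $\lambda^{|\ell|}\mu(\ell)1_{\ell\subseteq\Lambda}$ and an independent process, whose vacant set we call $\V'$. Let $Z$ be the diagonal matrix of variables $(z_x)_{x\in\Lambda}$. The numbers of visits of $\mathscr L_0$ to the vertices of $\Lambda$ have generating function $\det(I-Q)/\det(I-ZQ)$. For vectors $u,v$,
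\[
\frac1{\det(I-Z(Q+t\,uv^T))}=\frac1{\det(I-ZQ)}\sum_{k\ge0}t^k\big(v^T(I-ZQ)^{-1}Zu\big)^k,
\]
and $v^T(I-ZQ)^{-1}Zu=\sum_\gamma v(x_0)u(x_n)w(\gamma)z_{x_0}\cdots z_{x_n}$. So the coefficient of $t^k$ describes $\mathscr L_0$ together with $k$ paths.

MacMahon's master theorem (see \cite{VJ}) states that for every matrix $M$ on $\Lambda$,
\[
\det(I-ZM)^{-1}=\sum_{\mathbf n\in\{0,1,\dots\}^\Lambda}\frac{z^{\mathbf n}}{\mathbf n!}\,\per M[V_{\mathbf n},V_{\mathbf n}].
\]
Here $V_{\mathbf n}$ consists of $\mathbf n_x$ labelled copies of each $x$, and $M[\cdot,\cdot]$ is the matrix with the indicated rows and columns. The coefficient of $t^k$ in $\per(Q+tuv^T)[V_{\mathbf n},V_{\mathbf n}]$ equals
\begin{equation}\label{coef}
k!\sum_{I,J\subseteq V_{\mathbf n},\ |I|=|J|=k}u(I)\,v(J)\,\per Q[V_{\mathbf n}\setminus I,V_{\mathbf n}\setminus J],\qquad u(I)=\prod_{i\in I}u(i).
\end{equation}
Put $c(\mathbf n)=\det(I-Q)\,\E F(\V'\setminus\operatorname{supp}\mathbf n)/\mathbf n!\ge0$. Then $m_k$ is the sum over $\mathbf n$ of $c(\mathbf n)$ times \eqref{coef} with $u=v=\rho$. For $m_k'$ one takes $u=\rho1_{\rm even}$ and $v=\rho1_{\rm odd}$.

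Split $V_{\mathbf n}=E\cup O$, $I=I_E\cup I_O$ and $J=J_E\cup J_O$ by parity. Since $Q$ is symmetric and joins only vertices of opposite parity,
\[
\per Q[V_{\mathbf n}\setminus I,V_{\mathbf n}\setminus J]=\per Q[E\setminus I_E,O\setminus J_O]\cdot\per Q[E\setminus J_E,O\setminus I_O],
\]
where non-square matrices have permanent $0$ and the empty matrix has permanent $1$. Let
\[
\Psi_k(\mathbf n)=\sum_{I\subseteq E,\ J\subseteq O,\ |I|=|J|=k}\rho(I)\rho(J)\per Q[E\setminus I,O\setminus J].
\]
We obtain
\[
m_0=\sum_{\mathbf n}c\,\Psi_0^2,\qquad m_k'=k!\sum_{\mathbf n}c\,\Psi_0\Psi_k,\qquad m_{2k}\ge(2k)!\sum_{\mathbf n}c\,\Psi_k^2.
\]
In the last bound we kept only the terms with $|I_E|=|I_O|=|J_E|=|J_O|=k$. The claim follows from Cauchy--Schwarz and $(k!)^2\le(2k)!$.

\smallskip
\emph{Step 2: $m_k\le C^k\max_{j\le k}m_j'$.} Fix a finite set $S$ and let $\Phi(T)=\E F(\V\setminus(S\cup T))$. We claim that
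\begin{equation}\label{parity}
\sum_\gamma W(\gamma)\Phi(\gamma)\le C\sum_{\gamma:\ \rm odd\to even}W(\gamma)\Phi(\gamma)+C\,\Phi(\emptyset).
\end{equation}
Paths from an even to an odd vertex are handled by reversal. A path of even length $n\ge2$ is mapped injectively to $(x_0,\dots,x_n,x_{n-1})$, which has odd length, the same range, and weight at least $cW(\gamma)$. For a path of length zero, our assumption on $F$ gives $\Phi(\{x\})\le\sum_{x'\sim x}\Phi(\{x,x'\})$. The domino $\{x,x'\}$ belongs to the soup with probability at least $c$, independently of the other loops, so $\Phi(\{x,x'\})\le C\Phi(\emptyset)$. As $W$ has mass at most $1$, this proves \eqref{parity}. Applying \eqref{parity} to each of the $k$ paths in turn gives $m_k\le C^k\sum_j\binom kjm_j'$.

\smallskip
\emph{Step 3.} Let $M_k=\max_{j\le k}m_j$. By Steps 1 and 2, $M_k\le C^k\sqrt{m_0M_{2k}}$. Using this for $k=1,2,\dots,2^{i-1}$ we get $M_1\le C^i\,m_0^{1-2^{-i}}M_{2^i}^{2^{-i}}$. This is the assertion for $p=2^i$.
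\end{proof}

\section{Proof of Theorem~\ref{thm:approx}}\label{sec:approx}

We let $s$ grow to infinity and compensate by lowering $\beta$. The derivative in $s$ is a sum of influences of loops. We add such a loop one vertex at a time, and use Proposition~\ref{prop:holder} to forget the part that has already been added.

\begin{proposition}\label{prop:deriv}
Let $b\ge1$. For $\beta\in[1,b]$, $s\ge1$ and every local increasing event $A$, with $I_S=I_S(1_A)$ computed under $\P_{\beta,s}$,
\[
-\partial_s\P_{\beta,s}[A]\le Cs^{-9/8}\big(-\partial_\beta\P_{\beta,s}[A]\big)+Ce^{-s^c}\sum_{y\in\Z^d}I_{\B(y,3s)}.
\]
\end{proposition}

\begin{proof}
Put $\mathcal I=-\partial_\beta\P_{\beta,s}[A]=\sum_\ell a_s(\ell)\mu(\ell)I_\ell$. Keeping only dominoes, we get
\begin{equation}\label{dominoes}
\sum_yI_{\{y\}}\le\sum_{x\sim y}I_{\{x,y\}}\le C\,\mathcal I.
\end{equation}
We have $\partial_sa_s(\ell)\le Cs^{-2}|\ell|\lambda^{|\ell|}1_{\diam\ell\le3s}$, and $|\ell|\mu(\ell)$ is the weight $(2d)^{-|\ell|}$ summed over the closed paths representing $\ell$. By Russo's formula,
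\begin{equation}\label{closed}
-\partial_s\P_{\beta,s}[A]\le Cs^{-2}\sum_{\gamma\text{ closed},\ |\gamma|\ge2,\ \diam\gamma\le3s}w(\gamma)I_\gamma.
\end{equation}
The closed paths from $y$ of diameter greater than $s$ have total weight at most $C\sum_ne^{-n/s-cs^2/n}\le Ce^{-c\sqrt s}$. So such paths contribute at most $Ce^{-c\sqrt s}\sum_yI_{\B(y,3s)}$ to the sum.

Let $F_y(V)=1_A(V)-1_A(V\setminus\{y\})$. For a closed path $\gamma=(x_0,\dots,x_n)$ with $\diam\gamma\le s$, write
\[
I_\gamma=I_{\{x_0,x_1\}}+\sum_{i=2}^n\E F_{x_i}\big(\V\setminus\{x_0,\dots,x_{i-1}\}\big).
\]
By \eqref{dominoes}, the first terms contribute at most $C\mathcal I$. In the other terms put $y=x_i$ and $\gamma'=(x_0,\dots,x_{i-1})$, and sum over the rest of $\gamma$. With $g_\lambda(y,x)=\sum_n\lambda^n\prw_y[X_n=x]$, their contribution is at most
\begin{equation}\label{tip}
\sum_y\ \sum_{\substack{\gamma'\subseteq\B(y,s),\ |\gamma'|\ge1\\ \gamma'\text{ ends next to }y}}g_\lambda(y,x_0)\,w(\gamma')\,\E F_y(\V\setminus\gamma').
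\end{equation}
For fixed $y$ we apply Proposition~\ref{prop:holder} to $F_y$ and
\[
\rho(x)=c'\big(s^{-3/4}g_\lambda(y,x)+2^{-\|x-y\|}\big).
\]
The values of $\rho$ at neighbors differ by a factor of at most $2de$. The mass of $W$ is at most $\sum_{x,x'}\rho(x)g_\lambda(x,x')\rho(x')$. This is at most $1$ for small $c'=c'(d)$, because
\[
g_\lambda^3(y,y)=\sum_n\binom{n+2}2\lambda^n\prw_0[X_n=0]\le Cs^{3/2},
\]
where $g_\lambda^3$ is the third power of the matrix $g_\lambda$. Also $g_\lambda(y,x_0)w(\gamma')\le Cs^{3/4}W(\gamma')$ for the paths in \eqref{tip}, $\E F_y=I_{\{y\}}$, and $\E F_y^*\le I_{\B(y,s)}$. Since $u^{1-1/p}v^{1/p}\le eu+e^{1-p}v$ for $u,v\ge0$, the sum \eqref{tip} is at most
\[
Cs^{3/4}p^C\sum_y\big(I_{\{y\}}+e^{-p}I_{\B(y,s)}\big).
\]
Take for $p$ the largest power of $2$ with $p^C\le s^{1/8}$, and insert the bounds in \eqref{closed}, using \eqref{dominoes} once more.
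\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:approx}]
The upper bound is trivial. Let $\beta(t)=\alpha+C_1t^{-1/8}$, where $C_1$ is $8$ times the constant $C$ of Proposition~\ref{prop:deriv} for $b+1$. Since $I_{\B(y,3t)}=0$ unless $y\in\B_{n+3t}$, for large $t$ we have
\[
\tfrac d{dt}\,\P_{\beta(t),t}[A]\ge-C(n+t)^de^{-t^c}.
\]
As $t\to\infty$, $\P_{\beta(t),t}[A]\to\P[\V^\alpha\in A]$, because the loops meeting $\B_n$ have finite measure. Integrating from $s$ to $\infty$,
\begin{equation}\label{compare}
\P[\V^\alpha\in A]\ge\P_{\alpha+C_1s^{-1/8},\,s}[A]-Cn^de^{-s^c}.
\end{equation}
Bounded values of $s$ are absorbed in $C$. Now take $s=L/3$ and use \eqref{sandwich}.
\end{proof}

\section{Sharpness for the truncated loop soup}\label{sec:trunc}

\begin{proposition}\label{prop:trunc}
Fix $L\ge1$ and $\alpha>0$.
\begin{enumerate}
\item[(a)] If $\alpha>\alpha_*(L)$, then $\P[0\lr\partial\B_n\text{ in }\V^\alpha_L]\le Ce^{-cn}$.
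\item[(b)] If $\alpha<\alpha_*(L)$, then $\P[\B_n\nlr\infty\text{ in }\V^\alpha_L]\le Ce^{-cn}$.
\end{enumerate}
\end{proposition}

Part (a) is a routine use of the method of \cite{DRT}. Part (b) adapts the argument of \cite{DERST} to obstacles of bounded size. For a set $S$ of diameter at most $L$, let $\xi_S$ indicate that some loop has range $S$. The $\xi_S$ are independent and determine $\V^\alpha_L$, and each vertex lies in boundedly many $S$.

\begin{proof}[Proof of (a)]
Let $\theta_n(\alpha)$ be the probability in (a), with $\theta_0=1$, and let $f$ be the indicator of the event. The OSSS inequality \cite{OSSS} states that for any algorithm determining $f$, $\mathrm{Var}(f)\le\sum_S\delta_S\,\mathrm{Inf}_S$. Here $\delta_S$ is the probability that $\xi_S$ is revealed, and $\mathrm{Inf}_S\le2\alpha\,\mu[\ell\text{ has range }S]\,I_S(f)$ is the probability that resampling $\xi_S$ changes $f$.

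For $1\le k\le n$, explore the clusters in $\B_n$ that meet $\partial\B_k$. The variable $\xi_S$ is revealed only if $\B(S,1)\cap\B_n$ contains a vertex that lies on $\partial\B_k$ or is connected to it. The average of $\delta_S$ over $k$ is therefore at most $\frac Cn\sum_{j<n}\theta_j$. Since $1-\theta_n\ge c$, Russo's formula gives
\[
-\theta_n'\ge c\,\frac{n}{\sum_{j<n}\theta_j}\,\theta_n
\]
on compact intervals of $(0,\infty)$. By \cite[Lemma~3.1]{DRT}, this implies that there is a threshold above which $\theta_n$ decays exponentially and below which $\lim_n\theta_n>0$. The threshold must be $\alpha_*(L)$.
\end{proof}

\begin{proof}[Proof of (b)]
Fix $\alpha<\alpha'<\alpha''<\alpha_*(L)$ and write $\V=\V_L^{\alpha'}$. Let $\zeta_1,\zeta_2,\zeta_3$ be independent Bernoulli sets of density $\eps$. If $\eps$ is small, then
\begin{equation}\label{bombs}
\V\cup\B(\zeta_1\cup\zeta_2\cup\zeta_3,\,2L+5)\text{ is stochastically dominated by }\V^\alpha_L.
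\end{equation}
Indeed, toss a coin with small probability of heads for each pair $(z,S)$ with $S\cap\B(z,2L+5)\ne\emptyset$, and set $\xi_S=0$ if one of the coins of $S$ shows heads. The new variables are independent and dominate those at intensity $\alpha$. The vertices $z$ all of whose coins show heads form a Bernoulli set of positive density, independent of $\V$, and for them $\B(z,2L+5)$ has become vacant.

For finite $D$, let
\[
\mathcal U_D=(\V\setminus D)\cup\B\big((\zeta_1\cup\zeta_2)\setminus D,\,L+2\big),\qquad\mathcal U=\mathcal U_\emptyset.
\]
Let $\mathcal T_t(D)$ be the event that at least $t$ vertices of $\dext D$ are within distance $L+1$ of an infinite cluster of $\mathcal U_D$.

\begin{lemma}\label{l:touch}
For every $\eta\in(0,1)$ there is $c>0$ such that $\P[\mathcal T_t(D)]\ge(1-\eta)^t$ for all $n$, all finite $D\supseteq\B_n$ and $t=\lfloor cn\rfloor$.
\end{lemma}

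We prove the lemma below. Let $\mathcal C$ be the smallest set that contains $\B_n$, contains all the neighbors in $\mathcal U$ of each of its vertices, and contains $\B(z,2L+5)$ for each $z\in\mathcal C\cap\zeta_3$. If $\mathcal C$ is infinite, then $\B_{n+1}$ meets an infinite cluster of the set in \eqref{bombs}. So it suffices to bound $\P[|\mathcal C|<\infty]$.

For finite $A$, the event $\{\mathcal C=A\}$ depends only on $\zeta_3$, on the loops meeting $\B(A,1)$, and on $\zeta_1,\zeta_2$ in $D=\B(A,L+3)$. It is thus independent of $\mathcal T_t(D)$. If both events occur, then at least $t'=t(2L+9)^{-d}$ vertices of $\mathcal C$ are within distance $2L+5$ of an infinite cluster of $\mathcal U$. Given $\mathcal U$, we can build $\mathcal C$ vertex by vertex, looking at $\zeta_3$ at a vertex only after it has been added. Each vertex of the above kind makes $\mathcal C$ infinite with conditional probability at least $\eps$. Summing over $A$,
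\[
\P[|\mathcal C|<\infty]\,(1-\eta)^t\le(1-\eps)^{t'}.
\]
Choosing $\eta$ so small that $(1-\eps)^{t'}\le(1-\eta)^{2t}$ completes the proof.
\end{proof}

\subsection{Proof of Lemma~\ref{l:touch}}

Let $\mathcal N$ be an independent Bernoulli set of density $q=1-e^{-(\alpha''-\alpha')/4d^2}$. By \eqref{noise}, $\V\setminus\mathcal N$ percolates. Choose $a\in(0,1]$ with $1-\eps\le q^a$, and then $\delta>0$ and integers $r,m$ such that
\[
\delta+\delta^a\le\eta/2,\qquad\P[\B_r\lr\infty\text{ in }\V\setminus\mathcal N]\ge1-\delta^2,\qquad\big(1-\eps^{2(2r+1)^d}\big)^m\le\eta/2.
\]
Take at least $n/(2r+1)$ lines parallel to $e_1$ that meet $\B_n$ and are at mutual distance at least $2r+1$. Call \emph{ray} the part of such a line that follows its last vertex in $D$. Let $c=((m+1)(2r+1))^{-1}$, so that there are at least $(m+1)t$ rays.

Starting from $\mathcal K=\Z^d\setminus\B_N$, with $N$ large, we enlarge a set $\mathcal K$ in at most $t$ steps. We write $\mathcal K^+=\B(\mathcal K,L+1)$ and $O=\Z^d\setminus(\mathcal K^+\cup D)$, and stop once $|\mathcal K^+\cap\dext D|\ge t$. Before each step, the following will hold:
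\begin{itemize}\itemsep0pt
\item every vertex of $\mathcal K\cap\B_N$ is connected to $\Z^d\setminus\B_N$ in $\mathcal U_D$;
\item nothing has been revealed about $\zeta_2\cap O$, about the loops meeting $O$, or about $\zeta_1$ within distance $r$ of the unused rays.
\end{itemize}

To perform a step, choose $m$ unused rays whose first vertex is not in $\mathcal K^+$. On each of them we construct a \emph{seed}. For $x\in O$, let $\Sigma(x)$ be the component of $x$ in $\B(x,r)\cap O$. For connected $\Sigma\subseteq O$, let $E_D(\Sigma)$, resp.\ $E_{\mathcal K}(\Sigma)$, be the event that the cluster of $\Sigma$ in $\Sigma\cup((\V\setminus\mathcal N)\cap O)$ contains a neighbor of $D$, resp.\ of $\mathcal K^+$. The union of these two events for $\Sigma(x)$ is certain if $\B(x,r)\not\subseteq O$, and has probability at least $1-\delta^2$ otherwise, since $O$ is finite. By FKG, one of the two has probability at least $1-\delta$. Now let $x$ run along the ray until just before it enters $\mathcal K^+$. At the first vertex $E_D$ is certain, and at the last $E_{\mathcal K}$ is. So there are equal or consecutive vertices $x,x'$ such that both events have probability at least $1-\delta$ for the seed $\Sigma=\Sigma(x)\cup\Sigma(x')$.

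The $m$ seeds are disjoint. With probability at least $1-\eta/2$, one of them, say $\Sigma$, is contained in $\zeta_1$. Reveal its cluster $\Gamma$ in $\Sigma\cup(\V\cap O)$. Let $T$ be the set of vertices of $\Gamma$ adjacent to $\mathcal K^+$, and reveal $\zeta_2\cap T$. The step \emph{succeeds} if such a seed $\Sigma$ was found, $\Gamma$ contains a neighbor of $D$, and $T$ meets $\Sigma\cup\zeta_2$. If $\Sigma$ is not adjacent to $\mathcal K^+$, then $T\subseteq\mathcal N$ excludes $E_{\mathcal K}(\Sigma)$. Hence $\E[q^{|T|}]\le\delta$, and $\E[(1-\eps)^{|T|}]\le\delta^a$ by Jensen's inequality. In all cases, the step succeeds with conditional probability at least $1-\eta$.

After a success we add $\Gamma$ to $\mathcal K$. For some $z\in T$, the ball $\B(z,L+2)$ is contained in $\mathcal U_D$ and joins $\Gamma$ to the old set $\mathcal K$. The revealed loops meet $\B(\Gamma,1)$, so they lie in the new set $\mathcal K^+$. Thus both properties are preserved, and $|\mathcal K^+\cap\dext D|$ has increased. All steps succeed with probability at least $(1-\eta)^t$, and letting $N\to\infty$ gives the lemma.\qed

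\section{A finite size estimate}\label{sec:seed}

In this section we apply \eqref{compare} and Proposition~\ref{prop:deriv} with $b=\alpha_\infty+1$. The goal is the following statement.

\begin{proposition}\label{prop:seed}
There is an integer $C_2=C_2(d)$ with the following property. For all $\alpha\in[1,\alpha_\infty)$ and $\eta>0$ there are integers $r\ge1$, $N\ge10r$ and an intensity $\beta\in[\alpha,\alpha_\infty)$ such that, with probability at least $1-\eta$, in $\V^\beta$,
\begin{enumerate}\itemsep0pt
\item[(i)] $\B_r\lr\B(Ne_i,r)$ in $\B_{C_2N}$ for $i=1,\dots,d$;
\item[(ii)] all vertices of $\B_r$ that are connected to $\partial\B_{N/2}$ are connected to each other in $\B_{N/2}$.
\end{enumerate}
\end{proposition}

We first show that disconnection is very unlikely along some sequence of scales. As in \cite{DGRS}, the point is that otherwise the error term in Proposition~\ref{prop:deriv} can be absorbed in the derivative in $\beta$. We then merge clusters by sprinkling, in the spirit of \cite{BT}.

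\begin{lemma}\label{l:disc}
Let $\alpha\in[1,\alpha_\infty)$ and let $K,K'\ge2$ be integers. Put $D_r=\{\B_r\nlr\partial\B_{r^K}\}$. Then $\P[\V^\alpha\in D_r]\le r^{-K'}$ for infinitely many $r$.
\end{lemma}
\begin{proof}
Assume the contrary, and let $\beta(s)=\alpha+s^{-1/9}$. For large $s$ and $r=\lceil3s\rceil$, \eqref{compare} gives $\P_{\beta(s),s}[D_r]\ge\frac12r^{-K'}$.

Let $n\ge10s$. We apply Lemma~\ref{l:resample} to the decreasing events
\[
A=D_n,\qquad A'=\{\V\setminus\B(y,3s)\in D_n\},\qquad H=\{\B(y,r)\nlr\partial\B(y,r^K)\}.
\]
A path from $\B_n$ to $\partial\B_{n^K}$ has diameter greater than $2r^K$, so on $H$ it cannot visit $\B(y,3s)$. Hence $A'\cap H\subseteq A$. Each loop of the soup meets at most $s^C$ of the boxes $\B(y,r^K)$. Summing over $y$, we get at $\beta=\beta(s)$
\[
\sum_yI_{\B(y,3s)}(1_{D_n})\le s^C\,\partial_\beta\P_{\beta,s}[D_n].
\]
Since $\beta'(s)=-\frac19s^{-10/9}$, Proposition~\ref{prop:deriv}, applied to $D_n^c$, now yields
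\[
\tfrac d{ds}\,\P_{\beta(s),s}[D_n]\le\big(-\tfrac19s^{-10/9}+Cs^{-9/8}+Cs^Ce^{-s^c}\big)\,\partial_\beta\P_{\beta,s}[D_n]\le0
\]
for $s_0\le s\le n/10$, where $s_0$ does not depend on $n$. We may assume that $\beta(s_0)<\alpha_\infty$. By \eqref{compare} with $s=n/10$, then by \eqref{sandwich} and Proposition~\ref{prop:trunc}(b),
\[
\P[\V^\alpha\in D_n]\le\P_{\beta(s_0),s_0}[D_n]+Ce^{-n^c}\le Ce^{-n^c}.
\]
This contradicts our assumption.
\end{proof}

Let $\Lambda$ be a box. We call $Y$ a \emph{cluster count} if it is a function of the partition of $\V\cap\Lambda$ into clusters, with values in $\{0,1,\dots\}$, that does not increase when vertices are added or classes are merged. Let $Y^{xy}$ be its value after merging the clusters of $x$ and $y$ if both are vacant, and $Y^{xy}=Y$ otherwise.

\begin{lemma}\label{l:merge}
There is $C_3=C_3(d)$ such that for $r\ge2$, $s=r^{17d}$, $\beta<\alpha_\infty$ and every cluster count $Y$,
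\[
\sum_{x,y}\E_{\beta,s}[Y-Y^{xy}]\le r^{C_3}\,\partial_\beta\E_{\beta,s}[Y],
\]
where the sum is over pairs with $\|x-y\|\le3r$ and $\B(x,C_0r)\subseteq\Lambda$.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{l:resample} to $A=\{Y\le k\}$, $A'=\{Y^{xy}\le k\}$ and $H=\{x\lr y\text{ in }\B(x,C_0r)\}$, and sum over $k$. By Lemma~\ref{l:twopoint} and \eqref{sandwich},
\[
\E[Y-Y^{xy}]\le r^{C_0}\sum_{\ell:\,\ell\cap\B(x,C_0r)\ne\emptyset}\beta a_s(\ell)\mu(\ell)I_\ell(Y).
\]
Each loop with $a_s(\ell)>0$ appears for at most $r^C$ pairs $(x,y)$. Conclude by Russo's formula.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:seed}]
Put $\eps=(\alpha_\infty-\alpha)/4$, $J=2d+1$ and $C_2=J+2$. Fix an integer $K\ge3(C_3+3d)+1$ and let $K'=2dK$. We let $r\to\infty$ along the values given by Lemma~\ref{l:disc} at intensity $\alpha+3\eps$, and set $N=r^{K-1}$ and $s=r^{17d}$.

\smallskip
\emph{Property (i).} Let $\Lambda=\B_{C_2N}$ and $\Lambda_j=\B_{(J+1-j)N}$ for $0\le j\le J$. Let $Y_j$ be the smallest number of clusters of $\V\cap\Lambda$, each meeting $\partial\Lambda$, whose union is within distance $r$ of every vertex of $\Lambda_j$. Put $Y_j=|\Lambda|$ if there is no such family. These are cluster counts. Let $\mathcal G$ be the event that a family exists for $j=0$. For $\beta\le\alpha+3\eps$, the choice of $r$ and \eqref{sandwich} give $\P_{\beta,s}[\mathcal G^c]\le|\Lambda|r^{-K'}$.

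Suppose that $\mathcal G$ occurs and $Y_{j+1}\ge2$, and fix an optimal family for $\Lambda_j$. At least $Y_{j+1}$ of its members come within distance $r$ of $\Lambda_{j+1}$. Each of them meets every sphere $\partial\B_m$ with $(J-j)N+r\le m\le(J+1-j)N$. Let $\Gamma$ be one of these members. Such a sphere is connected, it meets $\Gamma$ and another member, and each of its vertices is within distance $r$ of some member. So there are $x\in\Gamma$, within distance $r$ of the sphere, and $y$ in another member, with $\|x-y\|\le2r+1$. For this pair $Y_j^{xy}<Y_j$. Varying $m$ produces at least $N/3r$ different $x\in\Gamma$. By Lemma~\ref{l:merge},
\[
r^{C_3}\,\partial_\beta\E_{\beta,s}[Y_j]\ge\frac N{3r}\Big(\E_{\beta,s}[Y_{j+1}-1]-|\Lambda|^2r^{-K'}\Big).
\]
Put $\beta_j=\alpha+3\eps-j\eps/J$ and $u_j=\E_{\beta_j,s}[Y_j-1]\ge0$. Integration over $[\beta_{j+1},\beta_j]$ gives $u_{j+1}\le N^{-1/2}u_j+o(1)$. Since $u_0\le CN^d$, we get $u_J\to0$. The event $\{Y_J=1\}$ implies (i), which is increasing. By \eqref{compare}, the probability of (i) in $\V^\beta$ tends to $1$, uniformly in $\beta\le\alpha+\eps$.

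\smallskip
\emph{Property (ii).} Let $Y$ be the number of classes into which $\partial\B_{N/3}$ is divided by vacant paths in $\B_{N/3}$, each occupied vertex forming a class of its own. This is a cluster count, and $Y\le CN^{d-1}$. For $x,y\in\B_r$, let $A'$ be the event that both are connected to $\partial\B_{N/2}$, and $A\subseteq A'$ the event that they are also connected to each other in $\B_{N/2}$. For $u\in\B_{N/10}$, the translate of $A'\setminus A$ by $u$ implies $Y^{x+u,y+u}<Y$. Lemma~\ref{l:merge} gives
\[
\int_\alpha^{\alpha+\eps}\P_{\beta,s}[A'\setminus A]\,d\beta\le Cr^{C_3}/N.
\]
Let $\delta=C_1s^{-1/8}$. By \eqref{sandwich} and \eqref{compare},
\[
\P[\V^\beta\in A'\setminus A]\le\P_{\beta,s}[A'\setminus A]+\big(\P_{\beta,s}[A]-\P_{\beta+\delta,s}[A]\big)+CN^de^{-s^c}.
\]
The difference in parentheses has integral at most $\delta$ over $[\alpha,\alpha+\eps]$. Summing over $x,y$,
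\[
\int_\alpha^{\alpha+\eps}\P[\text{(ii) fails in }\V^\beta]\,d\beta\le Cr^{2d}\big(r^{C_3}/N+r^{-17d/8}\big)\longrightarrow0.
\]
So for large $r$, some $\beta\in[\alpha,\alpha+\eps]$ has the required properties.
\end{proof}

\section{Proof of Theorem~\ref{thm:lu}}\label{sec:lu}

The scheme is that of \cite{DRS2} and \cite[Section~5]{AS}: a renormalization produces a backbone that passes close to every long path, and a local surgery attaches vacant paths to it. In those papers the backbone is made of completely vacant frames, which are likely only at small intensity. Here it is a cluster of $\V^\beta$, for some $\beta>\alpha$, running inside thick frames, and only the long loops must avoid the frames. The gap between $\alpha$ and $\beta$ lets the surgery remove short loops from $\mathscr L^\alpha$ without changing $\V^\beta$ on the frames.

Fix $\alpha\in(0,\alpha_\infty)$ and $\alpha_0\in(\max\{\alpha,1\},\alpha_\infty)$. The construction depends on integers $l,M,T$ and on $\eta>0$. Let $r,N,\beta$ be given by Proposition~\ref{prop:seed} for $\alpha_0$ and $\eta$, and write $\mathscr L^\beta=\mathscr L^\alpha+\mathscr L'$ with $\mathscr L'$ an independent soup of intensity $\beta-\alpha$. Put
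\[
h=C_2N,\qquad R=MN\ \ (M\ge100C_2),\qquad R'=lR/5,\qquad\G=R\Z^d.
\]
We view $\G$ as a copy of $\Z^d$, and call two of its vertices $*$-neighbors if they are at distance $R$. For $x'\in\G$ let $\Q(x')=\B(x',R)$ and $\Q^\circ(x')=\B(x',R-1)$. A coordinate is \emph{near} if it is within distance $h$ of $R\Z$. The \emph{skeleton} $\Sk$ is the set of vertices of $\Z^d$ with at least two near coordinates.

\begin{definition}
Let $x'\in\G$.
\begin{enumerate}\itemsep0pt
\item[(1)] $x'$ is \emph{open} if the translates by $u$ of (i) and (ii) in Proposition~\ref{prop:seed} hold in $\V^\beta$ for all $u\in N\Z^d$ on the $2d$ segments from $x'$ to its neighbors in $\G$.
\item[(2)] A loop is \emph{local} for $x'$ if it is contained in $\B(x',R')$. The vertex $x'$ is \emph{tame} if the non-local loops of $\mathscr L^\beta$ avoid $\Sk\cap\B(x',2R)$ and enter $\Q(x')$ at most $T$ times in total.
\item[(3)] $x'$ is \emph{bad} unless it is both open and tame.
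\end{enumerate}
\end{definition}

Whether $x'$ is open depends only on $\V^\beta\cap\Sk\cap\B(x',2R)$. The \emph{anchor} of an open $x'$ is the first vertex of $\B(x',r)$ that is connected to $\partial\B(x',N/2)$ in $\V^\beta$. The paths given by (i) are glued together by (ii), so the anchors of neighboring open vertices $x',y'$ are connected in $\V^\beta\cap\B(x',2R)$.

\begin{lemma}\label{l:bad}
The parameters $l,M,\eta,T$ can be chosen so that for all $n\ge1$,
\[
\P[\text{a $*$-path of bad vertices leads from $0$ to distance }n]\le Ce^{-n^c}.
\]
\end{lemma}

Fix these parameters. Let $Z(x')$ be the set of vertices of $\Q(x')$ joined to the complement of $\Q(x')$ by an edge that is traversed by a loop of $\mathscr L^\alpha$. Let $U(x')$ be the component of $\Q(x')\setminus Z(x')$ containing $\Q^\circ(x')$. Partition $\G$ into finitely many classes, such that vertices in the same class are at distance greater than $2R'+2$. For a class $\G'$, let $\mathcal H$ be the $\sigma$-algebra generated by $\V^\beta\cap\Sk$ and, for all $y'\in\G'$, by $U(y')$ and the event that $y'$ is tame.

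\begin{lemma}\label{l:surgery}
There is $p_0>0$ such that for all $x'\in\G'$ and $x\in\partial\Q(x')$, on the event that $x'$ is tame and $x\in U(x')$,
\[
\P\big[x\text{ is connected in }\V^\alpha\cap\Q(x')\text{ to every vertex of }\B(x',r)\ \big|\ \mathcal H,\ \V^\alpha\setminus U(x')\big]\ge p_0.
\]
\end{lemma}

The two lemmas are proved in Sections~\ref{sec:bad} and \ref{sec:surgery}.

\begin{proof}[Proof of Theorem~\ref{thm:lu}]
Let $n$ be large, and let $\mathcal A_n$ be the event that every $*$-component $A$ of bad vertices has diameter at most $(n+\mathrm{dist}(0,A))^{1/2}$. By Lemma~\ref{l:bad}, $\P[\mathcal A_n]\ge1-Ce^{-n^c}$. The \emph{hull} of a finite $*$-connected $A\subset\G$ is the complement of the infinite component of $\G\setminus A$. Hulls of distinct $*$-components of a set are either nested, or disjoint and non-adjacent. The vertices outside the hull that are $*$-adjacent to $A$ form a connected set \cite{Ti}. Call a vertex \emph{free} if it lies in no hull of a $*$-component of non-open vertices. On $\mathcal A_n$ the following hold.
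\begin{enumerate}\itemsep0pt
\item[(1)] Any two free vertices are joined by a path of open vertices, which can be taken in $\B_{3n/2}$ if both lie in $\B_{n+R}$. (Take a shortest path and go around the hulls that it meets.)
\item[(2)] Every path in $\G\cap\B_{n+R}$ of diameter greater than $2\sqrt n$ contains a vertex outside all hulls of bad $*$-components. Such a vertex is free and tame. Likewise, $\G$ contains infinitely many free vertices.
\end{enumerate}
So on $\mathcal A_n$ there is a free vertex in $\B_{n/2}$, and its anchor lies in an infinite cluster of $\V^\beta\subseteq\V^\alpha$. This proves \eqref{lu1}.

Fix $z\in\B_n$ and a class $\G'$, and call $x'\in\G'$ a \emph{target} if it is free and tame. The set of targets is $\mathcal H$-measurable. We explore the cluster of $z$ in $\V^\alpha\cap\B_n$. First we reveal $\mathcal H$, the set $\V^\alpha$ outside $\bigcup_{x'\in\G'}U(x')$, and $\V^\alpha$ in the set $U(x')$ containing $z$, if there is one. As long as the known part of the cluster has a neighbor $x$ in an unrevealed $U(x')$, we choose such a pair by a fixed rule and reveal $\V^\alpha\cap U(x')$. Here $x\in\partial\Q(x')$, because $Z(x')$ is occupied. If $x'$ is a target, then by Lemma~\ref{l:surgery} this step connects $z$ to the anchor of $x'$ with conditional probability at least $p_0$. In the end, every $U(x')$ met by the cluster has been revealed. Consequently, with probability at least $1-(1-p_0)^k$, either the cluster meets $U(x')$ for at most $k$ targets, or $z$ is connected in $\V^\alpha\cap\B_{2n}$ to the anchor of a free vertex in $\B_{n+R}$.

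Rounding coordinates to $R\Z$ maps a path in $\B_n$ to a path in $\G$, and a vertex mapped to $x'$ lies in $U(x')$. By (2), on $\mathcal A_n$ a connected subset of $\B_n$ of diameter at least $n/10$ meets $U(x')$ for more than $c\sqrt n$ targets of some class. Take a union bound over $z$ and $\G'$. Outside an event of probability $Ce^{-n^c}$, every such subset of $\V^\alpha$ is connected in $\V^\alpha\cap\B_{2n}$ to the anchor of a free vertex in $\B_{n+R}$. By (1), these anchors are connected to each other in $\V^\alpha\cap\B_{2n}$. This proves \eqref{lu2}.
\end{proof}

\subsection{Proof of Lemma~\ref{l:bad}}\label{sec:bad}

We use embeddings of dyadic trees, in the following form (see \cite{Ra}, and Lemma~5.7 and the proof of Proposition~5.4 in \cite{AS}). For $l\ge10$ and $n\ge1$ there is a family of at most $(Cl)^{2d2^n}$ sets $\mathcal T\subset\G$, each of cardinality $2^n$, such that
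\begin{itemize}\itemsep0pt
\item every $*$-path from $0$ to distance $2l^nR$ contains one of the sets $\mathcal T$;
\item for $x'\in\mathcal T$ and $j\ge0$, at most $2^j$ points of $\mathcal T$ are within distance $l^{j+1}R/2$ of $x'$.
\end{itemize}
Fix such a $\mathcal T$. The balls $\B(x',R'+1)$, $x'\in\mathcal T$, are disjoint. Put
\[
A=\bigcup_{x'\in\mathcal T}\partial\B(x',3R),\qquad B=\bigcup_{x'\in\mathcal T}\dext\B(x',R').
\]
For these sets, $q\le Cl^{2-d}+C\sum_{j\ge1}(2l^{2-d})^j\le\frac1{2e}$ once $l=l(d)$ is large, and $\kappa\le C2^n$ by \eqref{harm}. By \eqref{exc}, the number of excursions from $A$ to $B$ in $\mathscr L^\beta$ exceeds $k2^n$ with probability at most $e^{(C-k)2^n}$. Otherwise, for at least half of the $x'\in\mathcal T$, at most $2k$ excursions start on $\partial\B(x',3R)$.

Condition on the endpoints of the excursions. If $x'\in\mathcal T$ is bad, then at least one of the following happens:
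\begin{itemize}\itemsep0pt
\item[(E1)] $x'$ is not open in the vacant set of its local loops;
\item[(E2)] an excursion visits $\Sk\cap\B(x',2R)$;
\item[(E3)] the excursions spend more than $T$ steps in $\Q(x')$.
\end{itemize}
The events for different $x'$ are conditionally independent. With probability at least $c$, no non-local loop meets $\B(x',2R)$, by \eqref{bigloops}, and this is independent of the local loops. So (E1) has probability at most $C\,\P[x'\text{ is not open}]\le CM\eta$.

The set $\Sk\cap\B(x',2R)$ is covered by boundedly many boxes $P$ congruent to $[-h,h]^2\times[-2R,2R]^{d-2}$. For $x\in P$ we have $\sum_{y\in P}g(x,y)\ge ch^2\log(R/h)$, so
\[
\capa(P)\le|P|\Big/\min_{x\in P}\sum_{y\in P}g(x,y)\le CR^{d-2}/\log M.
\]
By the Harnack inequality, conditioning the walk on its exit point from $\B(x',R')$ increases the probability of visiting a subset of $\B(x',2R)$, and the expected time spent there, by at most a constant factor. Given at most $2k$ excursions, (E2) and (E3) therefore have probabilities at most $Ck/\log M$ and $CkR^2/T$. Altogether,
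\[
\P[\text{all of }\mathcal T\text{ is bad}]\le e^{(C-k)2^n}+\Big(CM\eta+\frac{Ck}{\log M}+\frac{CkR^2}T\Big)^{2^{n-1}},
\]
where $C$ depends only on $d$. Choose $k$, then $M$, then $\eta$ (which fixes $R$), and finally $T$, so that the sum of these bounds over all $\mathcal T$ is at most $2^{-2^n}$. The lemma follows.\qed

\subsection{Proof of Lemma~\ref{l:surgery}}\label{sec:surgery}

We drop $x'$ from the notation. Let $\mathcal E$ be generated by the non-local loops of $\mathscr L^\alpha$ and of $\mathscr L'$, in which each maximal \emph{piece} inside $\Q$ is replaced by its first and last vertex. Given $\mathcal E$, the pieces are independent bridges, and the local loops form independent Poisson processes. We call an outcome of the pieces and of the local loops a \emph{filling}; there are countably many. The variables attached to the other vertices of $\G'$ are $\mathcal E$-measurable. Put
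\[
\Xi=\big(\V^\beta\cap\Sk,\ 1_{x'\text{ tame}},\ U,\ \V^\alpha\setminus U\big).
\]
It suffices to do the following. Given a filling for which $x'$ is tame and $x\in U$, we construct another one that has the same $\Xi$, realizes the connection, and has conditional probability at least $p_0$ given $\mathcal E$. Then its conditional probability given $\mathcal E$ and $\Xi$ is also at least $p_0$.

Call a vertex of $\partial\Q$ a \emph{face vertex} if it has exactly one neighbor outside $\Q$. Such a vertex $a$ has a unique neighbor $\bar a\in\Q^\circ$. The remaining vertices of $\partial\Q$ lie in $\Sk$. In particular, the endpoints of all pieces are face vertices outside $\Sk$, and $\Q\setminus(U\cup Z)\subseteq\Sk$.

We define a tunnel $\Pi\subseteq U$ as in \cite[Section~5.2]{AS}. If $x\in\Sk$, let $\Pi=\emptyset$. Otherwise $x$ is a face vertex, and $\Pi$ is the path that makes two steps from $x$ into $\Q$ and then runs parallel to the face, in a coordinate direction, until it reaches $\Sk$. For face vertices $a,b\notin\Sk\cup\{x\}$, there is a path from $\bar a$ to $\bar b$ in $\Q^\circ\setminus(\Sk\cup\Pi)$. Indeed, from $\bar a$ and from $\bar b$ move inwards until no coordinate is near, making first one step in a third direction if $\Pi$ is in the way. Then change the coordinates one at a time. In the same way, $\Q^\circ\setminus\Sk$ is connected.

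The new filling is defined as follows.
\begin{enumerate}\itemsep0pt
\item[(1)] A piece from $a$ to $b$ is replaced by $(a,\bar a,\dots,\bar b,b)$, where the middle part is a simple path in $\Q^\circ\setminus\Sk$. For pieces of $\mathscr L^\alpha$ we also let it avoid $\Pi$. This is possible because then $a,b\in Z$, while $x\notin Z$.
\item[(2)] The local loops of $\mathscr L^\alpha$ are replaced by one domino on each edge that they traverse and that has no endpoint in $U$.
\item[(3)] The local loops of $\mathscr L'$ are replaced by one domino on each edge traversed by a local loop of the original $\mathscr L^\beta$.
\end{enumerate}
There are at most $T$ pieces, and each new piece has conditional probability at least $(2d)^{-|\Q|-2}$. The local loops have finite total intensity, and the number of dominoes is bounded. So the new filling has conditional probability at least some $p_0>0$.

We check that $\Xi$ is unchanged. By (1), $x'$ is still tame, and together with (3) this shows that $\V^\beta\cap\Sk$ is unchanged. An edge that leaves $\Q$ and is traversed by $\mathscr L^\alpha$ has no endpoint in $U$. Thus $Z$ and $U$ are unchanged, and $Z$ remains occupied. No new vertex outside $U$ is covered by $\mathscr L^\alpha$. Conversely, let $y\notin U\cup Z$ be covered by the original $\mathscr L^\alpha$. If a non-local loop covers $y$, then $y\notin\Q$ by tameness, and $y$ is still covered. If a local loop does, then an edge that it traverses at $y$ has no endpoint in $U$, so $y$ is covered by a domino from (2). Hence $\V^\alpha\setminus U$ is unchanged.

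In the new filling, $\Pi\cup(U\cap\Sk)\subseteq\V^\alpha$. The set $\Q^\circ\cap\Sk$ contains $\B(x',r)$ and is connected: since $d\ge3$, the coordinates of any of its vertices can be moved one at a time to those of $x'$ while two of them stay near. If $x\notin\Sk$, the tunnel joins $x$ to this set. If $x\in\Sk$, follow a path in $U$ from $x$ to $\Q^\circ$ up to its first face vertex $a$. This part of the path lies in $\Sk$, and so does $\bar a$. In both cases $x$ is connected to all of $\B(x',r)$.\qed

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

It remains to locate $\alpha_*$ relative to $1$. We use the second moment method for oriented paths, as in \cite{CD}.

\begin{proposition}\label{prop:one}
If $d\ge5$, then $\alpha_*\ge1.1$.
\end{proposition}
\begin{proof}
Let $\phi(x)=\mu[0\in\ell,\ x\in\ell]$. Then
\[
\sigma:=\sum_x\phi(x)\le\sum_{\ell\ni0}|\ell|\,\mu(\ell)\le\sum_nn\,\prw_0[X_n=0]=\sum_xg(0,x)^2-g(0,0).
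\]
We have $\prw_0[X_n=0]=\E[(\frac1d\sum_{i=1}^d\cos\vartheta_i)^n]$ with independent uniform angles $\vartheta_i$. By Jensen's inequality, this is non-increasing in $d$. For $d=5$, $g(0,0)=1.156\ldots$ and $\sum_xg(0,x)^2=1.934\ldots$; see \cite{HS} for rigorous evaluations. (They equal $\int_0^\infty t^je^{-t}I_0(t/5)^5\,dt$ for $j=0,1$, where $I_0$ is the modified Bessel function.) So $\sigma\le0.8$ for all $d\ge5$.

Let $\gamma,\gamma'$ be independent walks from $0$ with steps uniform on $\{e_1,\dots,e_5\}$, and let $u_j=\max_y\prw[\gamma_j=y]$. The $u_j$ are non-increasing, and Stirling's formula gives $u_{5k}\le\sqrt5/(2\pi k)^2$. The multinomial probabilities $u_1,\dots,u_9$ are at most
\[
0.2,\quad0.08,\quad0.048,\quad0.0384,\quad0.0384,\quad0.0231,\quad0.0162,\quad0.013,\quad0.0117.
\]
Hence $\sum_{j\ge1}u_j\le0.469+\frac{5\sqrt5}{4\pi^2}\big(\frac{\pi^2}6-1\big)\le0.66$.

Let $\alpha=1.1$, and let $W_n$ be the average of $1_{\pi\subseteq\V^\alpha}/\P[\pi\subseteq\V^\alpha]$ over the $5^n$ possible paths $\pi=\gamma[0,n]$. Then $\E W_n=1$, and, with $\mathrm E$ denoting expectation over $\gamma,\gamma'$,
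\[
\E W_n^2=\mathrm E\exp\big(\alpha\,\mu[\ell\text{ meets }\gamma[0,n]\text{ and }\gamma'[0,n]]\big)\le\mathrm E\exp\Big(\alpha\sum_{t=0}^nb_t\Big),\qquad b_t=\sum_{\max\{i,j\}=t}\phi(\gamma_i-\gamma'_j).
\]
The coordinates of $\gamma_i-\gamma_j'$ add up to $i-j$. So the differences appearing in $b_t$ are distinct, and $b_t\le\sigma$. For the same reason, each $x$ can occur for only one value of $i-j$. Let $\mathcal F_t$ be generated by both walks up to time $t$. Given $\mathcal F_t$, the expected number of pairs with $\gamma_i-\gamma'_j=x$ and $\max\{i,j\}>t$ is therefore at most $\sum_{k\ge1}u_k$, as one sees by conditioning also on the walk with the smaller index. By convexity,
\[
\mathrm E\Big[\sum_{t'>t}(e^{\alpha b_{t'}}-1)\ \Big|\ \mathcal F_t\Big]\le\frac{e^{\alpha\sigma}-1}\sigma\cdot0.66\,\sigma\le0.66\,(e^{0.88}-1)\le0.95.
\]
Let $m$ be the supremum of $\mathrm E[\exp(\alpha\sum_{t<t'\le n}b_{t'})\mid\mathcal F_t]$ over $t$ and all histories; it is finite. The identity
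\[
\exp\Big(\alpha\sum_{t<t'\le n}b_{t'}\Big)=1+\sum_{t<t'\le n}(e^{\alpha b_{t'}}-1)\exp\Big(\alpha\sum_{t'<t''\le n}b_{t''}\Big)
\]
gives $m\le1+0.95m$. Thus $\E W_n^2\le20e^{\alpha\sigma}$, and $\P[W_n>0]\ge c$ uniformly in $n$. So $\V^\alpha$ percolates.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:one} or by assumption, $\alpha_\infty\ge\alpha_*>1$. Theorem~\ref{thm:lu} gives \eqref{lu1} and \eqref{lu2} for all $\alpha<\alpha_\infty$. In particular $\alpha_*=\alpha_\infty$, and (a) holds. If $\alpha>\alpha_*$, then $\alpha>\alpha_*(L)$ for some $L$, and (b) follows from Proposition~\ref{prop:trunc}(a), since $\V^\alpha\subseteq\V^\alpha_L$.
\end{proof}

For any $d\ge3$, Theorem~\ref{thm:lu} shows that $\alpha_\infty\le\max\{\alpha_*,1\}$. The last argument then gives exponential decay for all $\alpha>\max\{\alpha_*,1\}$, as claimed in the introduction.

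\end{document}
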